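\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\HH}{\mathcal H}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Drop}{Drop}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The resonant triangular Hilbert--Carleson operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $d$, the triangular Hilbert--Carleson operator
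$$TC_d(F,G)(x,y):=\sup_{\deg P\le d}\ \sup_{0<\ep<R}\Big|\int_{\ep<|t|<R}F(x+t,y)\,G(x,y+t)\,e^{iP(t)}\,\frac{dt}{t}\Big|$$
maps $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ into $L^r(\R^2)$ for $2<p_1,p_2<\infty$ and $\frac1{p_1}+\frac1{p_2}=\frac1r$. All real polynomial phases are admitted, the linear ones included. As a consequence, the resonant bilinear Hilbert--Carleson operators $BC^1$, $BC^2$ and $BC_d$ of Benea, Bernicot, Lie and Vitturi are bounded in this range, uniformly in the slopes.

The proof does not use tiles. It describes the linearizing phase by lists of polynomials attached to the rows and columns of the plane, and has two parts:
\begin{itemize}
\item a \emph{heat flow estimate}, by which lists of length $M$ cost a power of $\log M$;
\item a \emph{compression theorem}, by which lists of length $M$ can be replaced, with a small error, by lists whose length is a power of $\log M$.
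\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

The operator $TC_d$ defined in the abstract combines the triangular Hilbert transform with the polynomial Carleson operator. Three of its properties govern the analysis:
\begin{enumerate}[label=(P\arabic*)]
\item it commutes with translations and dilations;
\item its inputs are entangled, each being translated in a different variable;
\item it is invariant under
$$F(x,y)\mapsto e^{iq_y(x)}F(x,y),\qquad G(x,y)\mapsto e^{ip_x(y)}G(x,y),$$
where $q_y$ and $p_x$ are \emph{arbitrary measurable families} of real polynomials of degree at most $d$.
\end{enumerate}
By (P3), every row and every column may choose its own origin in frequency.

\subsection{Main result}

\begin{theorem}\label{main}
Let $d\ge1$, $2<p_1,p_2<\infty$ and $\frac1r=\frac1{p_1}+\frac1{p_2}$. Then
$$\|TC_d(F,G)\|_{L^r(\R^2)}\lesssim_{d,p_1,p_2}\|F\|_{L^{p_1}(\R^2)}\|G\|_{L^{p_2}(\R^2)}.$$
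\end{theorem}

\begin{corollary}\label{cor}
For the same exponents, and with a constant independent of $a,b\in\R$,
$$\Big\|\sup_{\deg P\le d}\ \sup_{0<\ep<R}\Big|\int_{\ep<|t|<R}f(x+at)\,g(x+bt)\,e^{iP(t)}\frac{dt}t\Big|\Big\|_{L^r(\R)}\lesssim\|f\|_{L^{p_1}(\R)}\|g\|_{L^{p_2}(\R)}.$$
\end{corollary}

\begin{proof}
The case $a=b=0$ is a limit of the others. Otherwise dilate $t$ so that $a^2+b^2=1$, and restrict the supremum to $R\le R_0$. Apply Theorem \ref{main} to $f(ax+by)$ and $g(ax+by)$, both cut off to the strip $|bx-ay|\le T$. Divide by $T^{1/r}$, and let first $T$ and then $R_0$ tend to infinity.
\end{proof}

\begin{observation}
For $(a,b)=(-1,1)$, the operator in Corollary \ref{cor} dominates the three operators proposed as open problems in \cite[Section 1.4]{BBLV}: $BC^2$ (phases $\lambda t^2$), $BC^1$ (phases $\lambda t$) and $BC_d$ (all polynomial phases). These problems therefore have an affirmative answer for $2<p_1,p_2<\infty$. For $b=0$ one recovers the polynomial Carleson theorem on $L^p$, $p>2$, which we do not use.
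\end{observation}

\subsection{Motivation and historical context}

\subsubsection{The Carleson operator}
Carleson \cite{C} and Hunt \cite{H} bounded the maximally modulated Hilbert transform with linear phases, and Fefferman \cite{F} gave a second proof. Stein and Wainger \cite{SW} treated polynomial phases without a linear term. Lie \cite{L1} treated all polynomial phases; see also \cite{ZK2}.

\subsubsection{The bilinear Hilbert--Carleson operator}
The bilinear Hilbert transform was bounded by Lacey and Thiele \cite{LT}, and uniformly in the slopes by Grafakos and Li \cite{GL}. Benea, Bernicot, Lie and Vitturi \cite{BBLV} inserted a maximal modulation $e^{i\lambda t^a}$ with $a\notin\{1,2\}$. Their proof rests on decay in the height of the phase, which the additional symmetries rule out for $a\in\{1,2\}$. They regard $a=1$ as closer to the trilinear Hilbert transform than to the operators then understood. Lie \cite{L2} recently treated an approximate quadratic resonance, as a step towards exact ones.

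\subsubsection{The triangular Hilbert transform}
This operator goes back to \cite{DT,KTZ}. Only cancellation estimates were known \cite{ZK1,DKT} until OpenAI \cite{O} bounded its maximal truncation on $L^3\times L^3$. Li, Liu, Wang and Wu \cite{LLWW} extended that maximal bound to $2<p_1,p_2<\infty$. Theorem \ref{main} thus adds the supremum over all polynomial phases in the whole range of \cite[Theorem A]{LLWW}.

The linear phase already leads to the next simplex. The functions
$$e^{i\lambda(x_1,x_2)x_0},\quad H(x_1,x_2)e^{i\lambda(x_1,x_2)(x_1+x_2+x_3)},\quad F(x_2,x_0+x_3),\quad G(x_1,x_0+x_3)$$
formally exhibit $TC_1$ as a case of the simplex Hilbert form with four functions, for which no uniform bound is known.

\subsection{Some related open questions}
We do not treat input exponents at most $2$, or equal to $\infty$. In particular, Corollary \ref{cor} does not reach the range $r>\frac23$ of the non-resonant theorem in \cite{BBLV}. It would also be interesting to find a compression theorem for the general simplex form with four functions.

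\subsection{Structure of the paper}
Section \ref{s2} is an overview. Section \ref{s3} reduces Theorem \ref{main} to a logarithmic bound and a compression theorem. Section \ref{s4} contains the heat flow estimate, from which the logarithmic bound is derived in Section \ref{s5}. Sections \ref{s6} and \ref{s7} provide the tools for the compression theorem, which is proved in Section \ref{s8}.

\section{General overview of the proof}\label{s2}

After a change of variables, the operator at the point $(x,y)$ is a singular integral in $z$ of $F(y,z)G(x,z)e^{iP_{xy}(z)}$. A phase of the form $p_x+q_y$ can be absorbed in the inputs. We therefore give each column $x$ and each row $y$ a list of polynomials. A point is \emph{captured} at a given scale if, at that scale, $P_{xy}$ is close to a sum $p+q$ from its two lists.

Initially the lists are finite but arbitrarily long. We regard their entries as the vertices of a bipartite graph, whose edges are the points. Going from large to small scales, we follow each edge until $G(x,\cdot)e^{ip}$ \emph{resonates}, that is, correlates with one of a few functions assigned to the other vertex of the edge. We then prove two facts.
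\begin{enumerate}[label=(\Roman*)]
\item The scales before the first resonance contribute little.
\item From the first resonance on, most points are captured by new lists. The new column lists are short. The new row lists are short if the old ones were.
\end{enumerate}
Applying this twice, with rows and columns exchanged, shortens all lists from $M$ to $(\log M)^C$. The errors are summable under iteration.

The closest earlier works are \cite{O} and \cite{LLWW}. From \cite{O} we take the heat flow of an energy built from two adjacent matrices, the use of two Gaussian widths, and the entrywise estimate of energy jumps. These in turn develop the telescoping arguments of Kova\v c \cite{K} and Durcik \cite{D}. Splitting by row and column densities, and using resolvents to control mixed products, both appear in \cite{LLWW}. We need a gain from the operator norm of a signed, moving kernel, and so we prove our own version. We also use Carleson's idea of ignoring a frequency until its coefficient becomes large, the Rademacher--Menshov decomposition, energy increments as in \cite{FK}, level sets as in \cite{BL}, and random sampling in the spirit of \cite{Cl}.

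\subsection*{Notation}
Constants may depend on $d$. We write $e(t)=e^{it}$, $\ell_j=2^{-j}$ and $\varphi_j(t)=2^j\varphi(2^jt)$. A $j$-interval or $j$-square has side $\ell_j$, and \emph{later} scales have larger $j$. The center of $I$ is $c_I$. Dyadic intervals are standard unless another grid is mentioned. A function is \emph{admissible} if it is smooth, is supported in $[-4,4]$, and has vanishing moments of orders $0,1,2$. Choices that depend on a point, a row or a column are made from finite sets in a fixed order, and hence are measurable.

\section{Initial reductions}\label{s3}

\subsection{The local problem}
Let $\chi$ be even, smooth, supported in $[-1,1]$ and equal to $1$ near $0$, with $\int\chi=0$. Then $\psi(t)=(\chi(t)-\chi(2t))/t$ is admissible and $\sum_j\psi_j(t)=1/t$. Replacing a sharp truncation by a sum of consecutive $\psi_j$ costs at most a constant times $(\mathcal M_x|F|^2\,\mathcal M_y|G|^2)^{1/2}$, where $\mathcal M_x,\mathcal M_y$ are the one-variable maximal operators. This is acceptable because $p_1,p_2>2$.

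By monotone convergence we may use finitely many scales and finitely many polynomials. Put $t=x+y+z$, and rename $F(z-y,y)$ as $F(y,z)$ and $G(x,z-x)$ as $G(x,z)$. After linearizing the phase, we must estimate sums of consecutive terms
$$t_j(x,y)=\int F(y,z)G(x,z)e(P_{xy}(z))\,\psi_j(x+y+z)\,dz,$$
where $P_{xy}$ takes finitely many values. Indeed, one may restrict the supremum to polynomials in $z$ with rational coefficients. Set
$$z_0=-x-y,\qquad w_j=[z_0-\ell_j,z_0+\ell_j].$$

\begin{theorem}\label{local}
Let $|F|,|G|\le1$, and let $j^+:[0,1)^2\to\{0,\dots,N\}$ be measurable. Put
$$T^*=\max_{0\le j_1\le j_2\le j^+}\Big|\sum_{j=j_1}^{j_2}t_j\Big|,\qquad \ff=\sup_{j\le j^+}\fint_{w_j}|F(y,\cdot)|^2,\qquad \fg=\sup_{j\le j^+}\fint_{w_j}|G(x,\cdot)|^2.$$
Then, for $E\subset[0,1)^2$ and $0<\theta\le\frac12$,
$$\int_ET^*\lesssim\log^C(1/\theta)\int_E\sqrt{\ff\fg}+\theta .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{local}]
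Let $p_3=r'$. The range of exponents is open. By multilinear interpolation it suffices to take $|F|\le\one_{E_1}$ and $|G|\le\one_{E_2}$, and to bound the integral of the maximal sum over $E_3$ by $\prod_i|E_i|^{1/p_i}$.

For a dyadic square $Q=I\times J$, let $K_Q$ have length $4|I|$ and center $-c_I-c_J$. Let $d_1(Q),d_2(Q),d_3(Q)$ be the densities of $E_1,E_2,E_3$ in $J\times K_Q$, $I\times K_Q$ and $Q$. For dyadic numbers $\rho_i\le1$, consider the \emph{layer} of those $Q$ for which the maximum of $d_i$ over $Q$ and its ancestors lies in $(\rho_i/2,\rho_i]$, for $i=1,2,3$. By the maximal theorem, the maximal squares of the layer have total area
$$\lesssim\min_i|E_i|/\rho_i\le\prod_i(|E_i|/\rho_i)^{1/p_i}.$$

Rescale one maximal square $Q_0$ to $[0,1)^2$, restrict $F,G$ to $z\in K_{Q_0}$, and let $j^+$ be the last scale at which a point lies in the layer. Then $\int\ff\lesssim\rho_1\log(2/\rho_1)$ and $\int\fg\lesssim\rho_2\log(2/\rho_2)$. The first squares outside the layer partition $Q_0$. On each of them $E_3$ has density at most $4\rho_3$, while $\ff$ is comparable to a function of $y$ and $\fg$ to a function of $x$. The Cauchy--Schwarz inequality therefore gives
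$$\int_{E_3}\sqrt{\ff\fg}\lesssim\Big(\int\ff\Big)^{b_1}\Big(\int\fg\Big)^{b_2}\rho_3^{b_3}$$
for $b=(\frac12,\frac12,\frac12)$. H\"older's inequality gives the same whenever $b_1+b_2+b_3=1$ and $0\le b_1,b_2\le\frac12$. By taking a geometric mean we obtain it for $b_i=\frac1{p_i}+2\ep$, with some small $\ep>0$.

Theorem \ref{local} with $\theta=\rho_1\rho_2\rho_3/2$ now bounds the contribution of $Q_0$ by $|Q_0|\prod_i\rho_i^{1/p_i+\ep}$. Summing over the squares $Q_0$ and over the layers completes the proof.
\end{proof}

\subsection{Systems of labels}
From now on $|F|,|G|\le1$, and points lie in $[0,1)^2$. For a polynomial $r$ of degree at most $d$, let $|r|_j$ be its oscillation on $w_j$. This is nonincreasing in $j$, and $|r|_{j+k}\lesssim2^{-k}|r|_j$. We also use van der Corput's estimate
\begin{equation}\label{vdc}
\Big|\fint_Ke(r)\Big|\lesssim(\operatorname{osc}_Kr)^{-1/d},
\end{equation}
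which remains true with a fixed smooth amplitude.

\begin{definition}
A \emph{label} is a pair consisting of an interval, called its window, and a real polynomial of degree at most $d$. A \emph{system} $\Sy$ of size $(m,n,\Lambda)$, where $m,n,\Lambda\ge2$, assigns finitely many labels $(W,q)$ to each row $y$ and finitely many labels $(W',p)$ to each column $x$, with
$$\int\sum|W|\,dy\le m,\qquad\int\sum|W'|\,dx\le n.$$
The system \emph{captures} a polynomial $P$ at the point $(x,y)$ and the scale $j$ if some labels of this row and this column satisfy
$$w_j\subset W\cap W',\qquad|P-p-q|_j\le\Lambda.$$
They then do so at all later scales. We let $s_\Sy(x,y)$ be the first $j\ge0$ at which $P_{xy}$ is captured, or $N+1$ if there is none up to $N$.
\end{definition}

All windows may be intersected with $[-3,1]$. The \emph{multiplicities} of a system are the suprema of $\sum\one_W$ over the rows and of $\sum\one_{W'}$ over the columns.

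\begin{observation}\label{mult}
Suppose that each interval of a finite family contains a point lying in at most $T$ intervals of the family. Then every point $z$ lies in at most $2T$ of them: consider the nearest such point on either side of $z$. Hence, by deleting the windows contained in $\{\sum\one_W>m/\theta\}$, and likewise for columns, we can make the multiplicities at most $2m/\theta$ and $2n/\theta$. This affects a set of points of measure at most $2\theta$.
\end{observation}

\begin{proposition}[Logarithmic bound]\label{log}
Suppose that the multiplicities of $\Sy$ and its tolerance $\Lambda$ are at most $M$. Then
$$\int_E\max_{s_\Sy\le j_1\le j_2\le j^+}\Big|\sum_{j=j_1}^{j_2}t_j\Big|\lesssim(\log M)^C\Big(\int_E\sqrt{\ff\fg}+M^{-1/2}\Big).$$
\end{proposition}

\begin{proposition}[Compression]\label{comp}
There is $\theta_0>0$ with the following property. Let $\Sy$ have size $(m,n,\Lambda)$, and let $\theta\le\min(\theta_0,1/\log(mn\Lambda))$. Then there is a system $\Sy'$ of size
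$$\big((m\Lambda/\theta)^C,\ \theta^{-C},\ \theta^{-C}\big)$$
such that, outside a set of measure $\theta$, the sum of $t_j$ over any interval of scales in $[s_\Sy,s_{\Sy'})$ has modulus at most $\theta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}, assuming Propositions \ref{log} and \ref{comp}]
We may suppose $\theta$ small. Give every column all values of $P_{xy}$, and every row the zero polynomial. This system has $s_\Sy=0$, and its three parameters are bounded by some finite $M_0$.

Given a system with parameters at most $M_k$, put $\vartheta_k=\min(\theta,1/\log M_k)$. Apply Proposition \ref{comp} with $\vartheta_k$, and then again with $\vartheta_k^2$ and with rows and columns exchanged. The resulting parameters are at most $M_{k+1}=\vartheta_k^{-C}$. Stop after the first step with $\vartheta_k=\theta$. Before that step the $\vartheta_k$ grow at least geometrically, so $\sum_k\vartheta_k\lesssim\theta$.

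The scales before the final capture split into intervals, at most one for each application of Proposition \ref{comp}. Using also Observation \ref{mult} and Proposition \ref{log}, we obtain a set $\mathcal E_\theta$ of measure $O(\theta)$ such that, for all $E$,
$$\int_{E\setminus\mathcal E_\theta}T^*\lesssim\log^C(1/\theta)\int_E\sqrt{\ff\fg}+\theta .$$
Apply this bound with $\theta^{2^k}$ to the set $\mathcal E_{\theta^{2^{k-1}}}$, and sum over $k\ge1$. This gives $\int_{\mathcal E_\theta}T^*\lesssim\theta^{1/2}$. Finally replace $\theta$ by $\theta^2$.
\end{proof}

\section{The multi-scale analysis: a triangular estimate for moving kernels}\label{s4}

\subsection{Preparatives}
A \emph{vertex space} is a finite measure space $X$ with a bounded position map $\xi\mapsto x(\xi)\in\R$. Let $X_I$ be the set of vertices with position in $I$. We write
$$\fint_I\cdots d\xi=\frac1{|I|}\int_{X_I}\cdots d\xi,\qquad|X'|_I=\frac{|X'|}{|I|};$$
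this normalized measure need not have mass one. Norms of a kernel on a square, and its absolute row and column sums, refer to the normalized measures. So do $\|\cdot\|_K$ and $\langle\cdot,\cdot\rangle_K$, in the variable $z\in K$.

Let $X,Y$ be vertex spaces. We consider kernels $A_j(\xi,\eta)$, $F_j(\eta,z)$ and $G(\xi,z)$, with bounded support in $z$. The scale $j$ runs over a finite interval ending at $N$, and all kernels are set to zero at scale $N+1$. We fix a dyadic grid in the plane of $A$, and another in the plane of $F$.

For a dyadic stopping time $\sigma\ge j$, let $A_\sigma$ be the kernel equal to $A_i$ over $\{\sigma=i\}$. We call it a \emph{delayed version} of $A_j$. Bounds for the row and column sums, or for the $L^1$, Hilbert--Schmidt or operator norm, that hold for each $A_i$ on $i$-squares also hold for $A_\sigma$ on $j$-squares. For the operator norm this follows from the Cauchy--Schwarz inequality over the stopping squares.

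A \emph{clock} is a family of numbers $v_Q\ge0$ indexed by the dyadic squares. Its mass is $\sum v_Q|Q|$, and $v_j$ denotes $\sum v_Q\one_Q$, summed over the $j$-squares.

Let $M\ge2$, $\frac1M\le\delta,\kappa\le1$ and $B,V\le M$, and let $C_0$ be a large absolute constant. Our hypotheses are the following.

\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item All entries, all Hilbert--Schmidt norms on $j$-squares, and the $L^1$ norms of $A_j$ on $j$-squares are $O(M)$. On $j$-squares, $A_j$ has operator norm $O(\delta)$, and its row and column sums are $O(1)$. Also $\|G\|_2^2\lesssim B$.

\item There is a clock $v$ of mass $O(V)$ with $\fint_Q|A_j-A_{j-1}|\le v_Q$ on dyadic $j$-squares. Either $F_j=F$ for all $j\le N$ and $\|F\|_2^2\lesssim B$, or there is a clock $v'$ of mass $O(B)$ with two properties. First, $F_j=F_{j-1}$ on $Q$ unless $v'_Q\ge1/M$. Second, for stopping times $j\le\sigma\le\sigma'$ and dyadic $j$-squares $Q$,
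$$\fint_Q|F_\sigma-F_{\sigma'}|^2\lesssim\frac1{|Q|}\int_Q\sum_{\sigma<i\le\sigma'}v'_i .$$

\item Let $I,J,K$ be $j$-intervals and $\omega=\exp(|c_I+c_J+c_K|/\ell_j)$. Let $A_\sigma,F_{\sigma'}$ be delayed versions of $A_j,F_j$. Then $\|F_{\sigma'}(\eta,\cdot)\|_K\lesssim\omega$ wherever $A_\sigma(\xi,\eta)\ne0$ in $X_I\times Y_J$. Moreover,
\begin{equation}\label{H3}
\sup_{\|b\|_K=1}\fint_J|A_\sigma(\xi,\eta)|\,|\langle F_{\sigma'}(\eta,\cdot),b\rangle_K|\,d\eta\lesssim\kappa\omega
\end{equation}
for $\xi\in X_I$ outside a set of normalized measure $O(M^{-2C_0})$. The exceptional set is empty if the delay is \emph{short}, meaning that $\sum_{j<i\le\sigma}v_i\le M^{-C_0}$ everywhere. The same statements hold with $X$ and $Y$ exchanged and with $G$ in place of $F_{\sigma'}$.
\end{enumerate}

A \emph{local kernel} on a $j$-square $Q$ is a function $k_Q=\partial_x\partial_y\partial_z\Theta_Q$, where $\Theta_Q$ is smooth, is compactly supported in $\{(x,y)\in\operatorname{int}Q,\ |x+y+z|\le4\ell_j\}$, and satisfies $|\partial^\beta\Theta_Q|\lesssim_\beta\ell_j^{2-|\beta|}$.

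\begin{observation}\label{grids}
An admissible $\varphi$ is the third derivative of a compactly supported function $\Psi$. Multiply $\ell_j^2\Psi((x+y+z)/\ell_j)$ by a smooth partition of unity in $(x,y)$ whose supports have side less than $\ell_j/3$. In each coordinate, such a support lies inside a $j$-interval of the standard grid or of the grid $\{\ell_j([0,1)+k+(-1)^j/3)\}$. Thus $\varphi_j(x+y+z)$ is a sum of local kernels over the $j$-squares of four dyadic grids.
\end{observation}

\begin{proposition}\label{tri}
Assume \textup{(H1)--(H3)}, and put $L=\log M$. Then
$$\sum_j\sum_Q\Big|\iiint A_j(\xi,\eta)F_j(\eta,z)G(\xi,z)\,k_Q\,d\xi\,d\eta\,dz\Big|\lesssim L^C\big(\delta B+\sqrt{\kappa VB}+M^{-1}\big).$$
Here $Q$ runs over the $j$-squares of a grid, and $k_Q$ is evaluated at $(x(\xi),y(\eta),z)$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Gaussian windows and energies}
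Let $\gamma_s$ be the centered Gaussian density of variance $s$. For a unit square $Q$, put
$$\Theta^s=\chi(s)\sum_{k<n}\frac{(-s\Delta/2)^k}{k!}\,\Theta_Q .$$
Then $\Theta_Q=-\int_0^1e^{s\Delta/2}(\partial_s+\Delta/2)\Theta^s\,ds$. The function $(\partial_s+\Delta/2)\Theta^s$ is $O(s^{n-1})$ and is supported in the support of $\Theta_Q$.

Fix an integer $i\ge0$. At variance $s\in(4^{-i-j-1},4^{-i-j}]$ we use the kernels of scale $j$. For $c\in\R^3$, define
\begin{gather*}
\tau(c,s)=s^{3/2}\partial_{c_1}\partial_{c_2}\partial_{c_3}\iiint AFG\,\gamma_s(x-c_1)\gamma_s(y-c_2)\gamma_s(z-c_3),\\
d\nu=\gamma_{4^is}(c_1+c_2+c_3)\,dc\,\frac{ds}s .
\end{gather*}
Since $n$ is arbitrary, rescaling the formula above reduces Proposition \ref{tri} to the same bound for $\int|\tau|\,d\nu$, with a permitted loss $2^{Ci}$. In the rest of this section, implicit constants may be as large as $2^{Ci}$.

For $a\in\{1,2\}^3$, let $\mu_k$ be the measure on the $k$-th vertex space with density $\gamma_{a_ks}(\cdot-c_k)$, and put $h_k=\sqrt s\,\partial_{c_k}\mu_k/\mu_k$. We regard the kernels as operators between the spaces $L^2(\mu_k)$, and $\|\cdot\|$ denotes the Hilbert--Schmidt norm. Bounds on $j$-squares pass to these Gaussian windows by summing over squares. The Gaussian factors in $\mu_k$ and $\nu$ absorb all powers of $\omega$.

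An \emph{energy} is a smooth function $\Phi(\mu_1,\mu_2,\mu_3)\ge0$ built from the kernels. Let $H_k$ be its second derivative at $t=0$ along $\mu_k\mapsto(1+th_k)\mu_k$. The heat equation gives
$$2s\,\partial_s\Phi=\sum_ka_k(s\,\partial_{c_k}^2\Phi-H_k).$$
After integration against a function of $c_1+c_2+c_3$, all the derivatives $\partial_{c_k}\partial_{c_l}\Phi$ give the same value. Hence, for any pair $k,l$,
\begin{equation}\label{heat}
\int(a_1H_1+a_2H_2+a_3H_3)\,d\nu\le(4^i+a_1+a_2+a_3)\int s\,\partial_{c_k}\partial_{c_l}\Phi\,d\nu+2\Drop(\Phi).
\end{equation}
Here $\Drop(\Phi)$ is the sum, over all transitions from a scale $j$ to $j+1$, of
$$\int(\Phi_{\rm before}-\Phi_{\rm after})\,\gamma_{4^is}(c_1+c_2+c_3)\,dc.$$
If $\Phi$ does not depend on one of the three measures, we can take the mixed term to be zero. All these operations are legitimate, because the kernels are bounded and the positions lie in a bounded set.

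\subsection{Decomposition according to the clocks}
Let $\bar v_j$ equal, on each $j$-square, the sum of $v$ over its children. Put $\mathsf t_j=\sum_{l<j}\bar v_l$. For dyadic $\alpha$ between $M^{-C_0}/2$ and $M^2$, let $\sigma_\alpha(j)$ be the last $l\in[j,N+1]$ with $\lfloor\mathsf t_l/\alpha\rfloor=\lfloor\mathsf t_j/\alpha\rfloor$.

This is a stopping time, and $\sum_{j<l\le\sigma_\alpha(j)}v_l<\alpha$. It changes with $j$ only when $\lfloor\mathsf t_j/\alpha\rfloor$ changes, which happens on squares of total area $O(V/\alpha)$. Telescoping in $\alpha$, we write $A_j$ as a sum of the following pieces:
\begin{itemize}
\item $O(L)$ \emph{slow} pieces, namely the differences $A_{\sigma_\alpha(j)}-A_{\sigma_{2\alpha}(j)}$ and the term $A_{\sigma_\alpha(j)}$ with the largest $\alpha$. Such a piece has $L^1$ norm $O(\alpha)$ on $j$-squares, and it changes on squares of total area $O(V/\alpha)$.
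\item One \emph{fast} piece $A_j-A_\sigma$, where the delay is short. It has $L^1$ norm $O(\alpha)$ on $j$-squares, with $\alpha=M^{-C_0}$.
\end{itemize}
The total $L^1$ variation of each piece is $O(V)$.

In the same way, a moving $F_j$ is a sum of $O(L)$ pieces. Each has squared Hilbert--Schmidt norm $O(\alpha')$ on $j$-squares and changes on squares of total area $O(B/\alpha')$, for some $\alpha'$. By (H2) there is no fast piece. From now on $F$ denotes one such piece, or the whole kernel if it does not move. In either case,
\begin{equation}\label{Fdrop}
\sum_j\int\|F_j-F_{j+1}\|\,\big(\|F_j\|+\|F_{j+1}\|\big)\,\gamma_{4^is}(c_1+c_2+c_3)\,dc\lesssim B,
\end{equation}
and the same holds for $G$.

\subsection{The energy at one vertex}
Let $V_1,V_2$ be the two kernels adjacent to the vertex $k$, regarded as maps into $L^2(\mu_k)$. Given thresholds $\lambda_1,\lambda_2$, put
$$T_l=\lambda_l^{-2}V_lV_l^*,\quad T=T_1+T_2,\quad S=T(1+T)^{-1},\quad\Phi(T)=\tr\big(T-\log(1+T)\big).$$
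Write $T=ZZ^*$. Then $\Phi(T)=\Phi(Z^*Z)$, and $Z^*Z$ is linear in $\mu_k$. It follows that
$$H_k=\HH:=\tr(Sh_kSh_k).$$
Each $T_l$ is linear in one of the other two measures; let $T_l'$ be its derivative. With $R=(1+T)^{-1}$, the other two Hessians are $\tr(RT_l'RT_l')\ge0$, and the corresponding mixed derivative is $\tr(RT_1'RT_2')$. Since $R\le(1+T_l)^{-1}$, the mixed derivative is bounded by the sum of the corresponding Hessians of $\Phi(T_1)$ and $\Phi(T_2)$. Each of these two energies depends on only two measures. So \eqref{heat} gives
\begin{equation}\label{star}
\int\HH\,d\nu\le C\Drop(\Phi(T))+C'\Drop(\Phi(T_1))+C'\Drop(\Phi(T_2)).
\end{equation}
The function $\Phi$ is $1$-Lipschitz for the trace norm. By \eqref{Fdrop}, the changes of $F$ or of $G$, taken with threshold $\lambda$, contribute $O(B/\lambda^2)$ to the right side of \eqref{star}.

\subsection{The mixed products}
\begin{lemma}\label{mixed}
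For $a=(2,1,2)$,
$$\int\|Ah_2F\|^2d\nu\lesssim L^C(\delta^2B+\kappa V+M^{-3}).$$
The symmetric estimate holds for $A$ and $G$.
\end{lemma}

\begin{proof}
We may let $A$ be a single piece, with parameter $\alpha$. We use two auxiliary bounds.

First, let $\HH_\lambda$ be the quantity $\HH$ at the vertex $z$ for the kernel $F$ alone, with threshold $\lambda$. By \eqref{star},
\begin{equation}\label{aux1}
\int\lambda^2\HH_\lambda\,d\nu\lesssim B.
\end{equation}
Second, apply \eqref{heat} to $\tr(A^*A)^2$. Its derivative with respect to an entry of $A$ is $O(M^2\alpha)$, and the variation of $A$ is $O(V)$. Hence
\begin{equation}\label{aux2}
\int\big(\|A^*h_1A\|^2+\|Ah_2A^*\|^2\big)d\nu\lesssim M^3\alpha.
\end{equation}

\medskip\noindent\textsf{The fast piece.}
Take $\Phi=\|AF\|^2$. Then $H_2=2\|Ah_2F\|^2$ and $H_1=H_3=0$, while
$$s\,\partial_{c_1}\partial_{c_3}\Phi=\tr(A^*h_1A\cdot Fh_3F^*).$$
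By \eqref{aux2}, and by \eqref{aux1} with $\lambda\approx M$, this term has integral $O(M^{C-C_0/2})$, which is $O(M^{-3})$ for large $C_0$.

At each transition we change $F$ first and $A$ second. The changes of $F$ cost $O(\delta^2B)$, by \eqref{Fdrop}. The rows of $AF$ have norm $O(\kappa)$ by (H3), with no exceptional set because the delay is short. The rows of $F$ met by $A$ have norm $O(1)$. So a change $\Delta A$ costs $O(\kappa\|\Delta A\|_{L^1})$, and these costs add up to $O(\kappa V)$.

\medskip\noindent\textsf{A slow piece.}
Let $A_0=A/(C\delta)$ have operator norm at most $\frac14$ in all windows. Fix an even integer $n$, equal to a large multiple of $L$. Let $\Psi$ be the maximum of
$$2\operatorname{Re}\sum_{v\ \rm odd}\langle f_v,A_0(f_{v-1}+f_{v+1})\rangle-\sum_{v=1}^n\|f_v\|^2,\qquad f_0=F,\quad f_{n+1}=0.$$
Here $f_v$ is a function on $X\times\R$ for odd $v$, and on $Y\times\R$ for even $v$. The maximizer satisfies $f_v=A_0(f_{v-1}+f_{v+1})$ for odd $v$, and $f_v=A_0^*(f_{v-1}+f_{v+1})$ for even $v$. By the Neumann series, for odd $v$,
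$$f_v=A_0\Gamma_vF,\qquad\|\Gamma_v\|_{\rm op}\lesssim2^{-v}.$$

After maximizing over the odd variables, the expression is affine in $\mu_1$. After maximizing over the even variables instead, it is affine in $\mu_2$. Now, if $l$ and $\mathsf Q$ are affine in a parameter, the second derivative of $\max_f(2\operatorname{Re}\langle l,f\rangle-\langle f,\mathsf Qf\rangle)$ is $2\langle g,\mathsf Q^{-1}g\rangle$, where $g=l'-\mathsf Q'f$. In both our cases $0<\mathsf Q\le1$. Therefore $H_3=0$ and
$$H_1\ge2\sum_{v\ \rm even}\|A_0^*h_1(f_{v-1}+f_{v+1})\|^2,\qquad H_2\ge2\sum_{v\ \rm odd}\|A_0h_2(f_{v-1}+f_{v+1})\|^2 ,$$
where $1\le v\le n$. Taking alternating sums, we obtain
\begin{equation}\label{alt}
\begin{aligned}
\max_{v\ \rm odd}\|A_0^*h_1f_v\|^2&\lesssim nH_1,\\
\|A_0h_2F\|^2&\lesssim nH_2+4^{-n}M^2\|A_0h_2A_0^*\|^2 .
\end{aligned}
\end{equation}

Next we estimate the mixed derivative. Let $\lambda_k$ be the singular values of $F$, and put $N^v=\Gamma_v^*A_0^*h_1A_0\Gamma_v$. In the singular bases of $F$,
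$$s\,\partial_{c_1}\partial_{c_3}\Psi=\sum_{v\ \rm odd}\tr(f_v^*h_1f_vh_3)=\sum_{v\ \rm odd}\sum_{k,l}\lambda_k\lambda_lN^v_{kl}(h_3)_{lk}.$$
Since $N^v$ is selfadjoint, \eqref{alt} gives
$$\sum_{k,l}\max(\lambda_k,\lambda_l)^2|N^v_{kl}|^2\le2\|N^vF\|^2\lesssim4^{-v}nH_1.$$
For dyadic $\lambda$, the sum of $\min(\lambda_k,\lambda_l)^2|(h_3)_{lk}|^2$ over the pairs with $\max(\lambda_k,\lambda_l)\in(\lambda/2,\lambda]$ is $O(\lambda^2\HH_\lambda)$. We use this for $\lambda>\lambda_*$, where $\lambda_*$ is a large negative power of $M$, and bound the remaining pairs directly. The result is
$$|s\,\partial_{c_1}\partial_{c_3}\Psi|\lesssim(nH_1)^{1/2}\Big(\sum_{\lambda_*<\lambda\lesssim M}\lambda^2\HH_\lambda\Big)^{1/2}+\lambda_*^2\HH_{\lambda_*}^{1/2}\|A_0^*h_1A_0\|.$$
By \eqref{heat}, \eqref{aux1}, \eqref{aux2} and absorption of $H_1$,
\begin{equation}\label{chain}
\int(H_1+H_2)\,d\nu\lesssim|\Drop(\Psi)|+L^2B+M^{-3}.
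\end{equation}

It remains to bound the drop. We have $\Psi=\langle A_0F,\Gamma A_0F\rangle$, where $\Gamma$ is bounded and depends on $A_0$ in a Lipschitz way, in operator norm. On a triple of $j$-intervals, the row $\xi$ of $AF$ has norm $O(\omega\fint|A(\xi,\eta)|\,d\eta)$. Outside the exceptional set it also has norm $O(\kappa\omega)$. Hence
$$\|AF\|^2\lesssim\omega^2(\kappa\alpha+M^{-2C_0})\lesssim\omega^2\kappa\alpha.$$
If $F$ moves, we also have $\|AF\|^2\lesssim\delta^2\alpha'$. A change on a square affects $A_0$ and $A_0F$ with Gaussian decay away from that square. The changes of $A$ therefore cost $O(\delta^{-2}\kappa\alpha\cdot V/\alpha)$, and those of $F$ cost $O(\alpha'\cdot B/\alpha')$. Thus $|\Drop(\Psi)|\lesssim\delta^{-2}\kappa V+B$.

Together with \eqref{chain}, \eqref{alt} and \eqref{aux2}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{tri}}
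Take $a=(2,2,2)$. Then $\tau=\tr(g_1Ag_2Fg_3G)$, where the functions $g_k=\sqrt s\,\partial_{c_k}\gamma_s/\gamma_{2s}$ are bounded. Denote by $V^{\le\lambda}$ and $V^{[\lambda]}$ the parts of an operator with singular values in $[0,\lambda]$ and in $(\lambda/2,\lambda]$. We use two facts.

First, for the two kernels adjacent to a vertex $k$,
\begin{equation}\label{f1}
\|(V_1^{\le\lambda_1})^*g_kV_2^{\le\lambda_2}\|^2\lesssim\lambda_1^2\lambda_2^2\,\HH,
\end{equation}
where $\HH$ is computed after changing $a_k$ to $1$. Indeed, $V_l^{\le\lambda_l}(V_l^{\le\lambda_l})^*\le2\lambda_l^2S$ by operator monotonicity. Put $D=(\gamma_s/\gamma_{2s})^{1/2}$, a bounded function. Then $g_k=Dh_kD$, with $h_k$ taken for $a_k=1$. Changing $a_k$ replaces $Z$ by $DZ$, and
$$DSD=DZ(1+Z^*Z)^{-1}Z^*D\lesssim DZ(1+Z^*D^2Z)^{-1}Z^*D.$$
This proves \eqref{f1}.

Second, $F^{[\lambda]}=F^{\le\lambda}\Gamma F^{\le\lambda}$ for an operator $\Gamma$ of norm at most $2/\lambda$. So, for any $A'$ and $G'$,
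\begin{equation}\label{f2}
|\tr(g_1A'g_2F^{[\lambda]}g_3G')|\lesssim\lambda^{-1}\|A'g_2F^{\le\lambda}\|\,\|F^{\le\lambda}g_3G'\|.
\end{equation}
The same holds with a band in either of the other two positions.

Let $\lambda_0$ be a large negative power of $M$. We first replace $(F,G)$ by $(F^{\le\lambda_0},G^{\le\lambda_0})$. The difference consists of $O(L)$ terms, with the pairs $(F^{[\lambda]},G^{\le\lambda})$ or $(F^{\le\lambda/2},G^{[\lambda]})$. By \eqref{f1} and \eqref{f2}, a term of the first kind is $O(\|Ag_2F\|\,\lambda\HH^{1/2})$, with $\HH$ taken at the vertex $z$. Here $\|Ag_2F\|$ is the norm in Lemma \ref{mixed}. That lemma and \eqref{star} give the required bound. The second kind is symmetric.

For the remainder, let $\delta'\approx\delta$ bound the operator norm of $A$. We telescope with the thresholds $2^{-k}(\delta',\lambda_0,\lambda_0)$, $k\ge0$. By \eqref{f1} and \eqref{f2}, the remainder is
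$$O\Big(\delta\lambda_0^2\sum_{k\ge0}8^{-k}\HH^{(k)}\Big),$$
where $\HH^{(k)}$ is the sum of the three vertex quantities for these thresholds. Sum \eqref{star} with these weights. The changes of $F$ and $G$ contribute $O(\delta B)$.

The summed energy has the form $\tr\phi(T)$, with $T$ taken at $k=0$ and with $0\le\phi'(t)\lesssim\sqrt t$. At the vertex $\eta$, its derivative with respect to the entry $A(\xi,\eta)$ is therefore at most
$$2\delta'^{-2}|(A\phi'(T))(\xi,\eta)|\lesssim\delta^{-2}\|A(\xi,\cdot)\|_{L^2(\mu_2)}\,T(\eta,\eta)^{1/2}\lesssim M^C/\lambda_0.$$
The vertex $\xi$ is similar. Thus the changes of $A$ contribute $O(\lambda_0M^CV)=O(M^{-1})$. \qed

\section{Discretization: the graph model}\label{s5}

\subsection{Construction}
Suppose that each point of a set $E$ carries a row label $(W,q)$, a column label $(W',p)$, and an interval of scales on which $w_j\subset W\cap W'$. Suppose that the multiplicities are at most $m$ and $n$, and fix $0<\ep\le1$.

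Given a point and one of its scales $j$, consider the points of $E$ in the same row that carry the same row label. Let $a$ be the least power of two that is at least $\ep/m$, and at least the density of this set in every dyadic interval $I\ni x$ with $|I|\ge\ell_j$. Define $a'$ in the same way for the column. Both numbers increase with $j$. So the scales of a point that belong to a given \emph{class} $(a,a')$ form an interval.

Fix a class. An \emph{edge} is a point that has a scale in this class, and $j^*$ denotes its last such scale. For each row label, take the union of the $w_j$ over its edges and their scales in the class. The connected components of this union are the row vertices $\eta$. They form a vertex space $Y$, with position $y$ and with measure $a\,dy$ times counting measure. Define $X$ in the same way, using $a'$.

Each edge joins the two components that contain its $z_0$. Put
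\begin{gather*}
F(\eta,z)=F(y,z)e(q(z))\one_\eta(z),\qquad G(\xi,z)=G(x,z)e(p(z))\one_\xi(z),\\
A_j^0(\xi,\eta)=(aa')^{-1}\,\one\{(\xi,\eta)\text{ is an edge and }j\le j^*\}.
\end{gather*}
The model has three properties.
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item For every $j\in\mathbb Z$, the row and column sums of $A^0_j$ on $j$-squares are $O(1)$. The measure $A_j^0\,d\xi\,d\eta$ is Lebesgue measure on the edges with $j\le j^*$.
\item The set $\{(\eta,z):z\in\eta\}$ has measure $O(|E|+\ep)$, and likewise for $X$.
\item At the scales of an edge in the class, $F(\eta,z)G(\xi,z)=F(y,z)G(x,z)e(p+q)$ on $w_j$.
\end{enumerate}
For (G2), use the multiplicity bound when $a$ has its least possible value. Otherwise each $w_j$ lies in $-y-3I$ for some interval $I$ in which the label has density greater than $a/2$, and the maximal theorem applies.

\subsection{Proof of Proposition \ref{log}}
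Split $E$ into $O(\log^2M)$ sets on which $\ff+1/M\approx\alpha$ and $\fg+1/M\approx\beta$. Give each point the labels that capture it at the scale $s_\Sy$. Each of its first $C\log M$ scales contributes $O(\sqrt{\alpha\beta})$. After those scales, $|P_{xy}-p-q|_j$ is at most $1$ and decays geometrically. So, up to a unimodular factor, we may replace $P_{xy}$ by $p+q$ at a total cost $O(\sqrt{\alpha\beta})$.

Build the graphs with $\ep=1/M$; there are $O(\log^2M)$ classes. In each class let $A_j$ be $A^0_j$, multiplied by a linearizing sign and by the indicator of the linearizing interval of scales. The kernels $A_j$, $F/\sqrt\alpha$ and $G/\sqrt\beta$ satisfy (H1)--(H3), with $M^C$ in place of $M$ and with
$$\delta=\kappa=1,\qquad B=V=|E|+1/M.$$
Indeed, each component is a union of intervals on which $|F|^2$ has mean $O(\alpha)$, so (G2) gives the value of $B$. The bounds for the rows in (H3) follow from the definitions of $\ff$ and $\fg$.

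Proposition \ref{tri} and Observation \ref{grids} now give the bound $(\log M)^C\sqrt{\alpha\beta}\,(|E|+1/M)$. Summing over the classes and over $\alpha,\beta$ completes the proof. \qed

\section{Structured and uniform components}\label{s6}

\subsection{Decomposition of an input}

\begin{lemma}\label{input}
Let $|F(\eta,z)|\le1$ and $\|F\|_2\lesssim1$, with the positions and the $z$-support in $[-3,1]$. Let $0<\kappa,\ep_0<1$, and fix a finite interval of scales. There is a finite family of \emph{atoms} $u$. Each consists of a dyadic $j_u$-square $R_u=J_u\times K_u$, a set $Y_u\subset Y_{J_u}$, and a function $b_u$ on $K_u$ with $|b_u|\le2$. The kernels
$$S_j=\sum_{j_u\le j}\one_{Y_u}\otimes b_u,\qquad U_j=F-S_j$$
have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $|S_j|\le1$ and $\sum_u|Y_u||K_u|\lesssim\kappa^{-2}$.
\item For $j$-intervals $J,K$, every delayed version $U_\sigma$, and every weight $w\ge0$,
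$$\fint_Jw\,|\langle U_\sigma(\eta,\cdot),b\rangle_K|\,d\eta\lesssim\Big(\kappa\fint_Jw+\ep_0\kappa^{-2}\sup w\Big)\|b\|_K.$$
\item The sequence $U_j$ satisfies \textup{(H2)} with $B=1$, provided that $M\ge1/\ep_0$.
\item The atoms are created in steps, each in one square, and these squares have total area $O(1/\ep_0)$. Call $u$ \emph{tame} if, up to its creation, at most $n_0$ atoms $u'$ satisfy $Y_{u'}\times K_{u'}\supset Y_u\times K_u$, and at most $n_0/\ep_0$ steps were made in squares containing $R_u$. Then
$$\sum_{u\ \rm tame}|R_u|\lesssim(2n_0/\ep_0)^{n_0+1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On each square $J\times K$ we keep a finite partition of $Y_J$ and a function $S$ that does not depend on $\eta$ within a part. We start with the trivial partition and $S=0$. Children inherit both.

For a set $Y'$, consider splitting every part along $Y'$ and replacing $S$, on each new part inside $Y'$, by the mean of $F$ over that part. We do this as long as some $Y'$ lowers $\fint|F-S|^2$ by at least $\kappa^2|Y'|_J+\ep_0$. The new parts inside $Y'$, with the increments of $S$, are the atoms of this step.

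The total decrease is at most $\|F\|_2^2$. This gives (i) and the area bound in (iv). An atom is determined by the list of steps at which its vertices were updated, which gives the rest of (iv).

Let $\|b\|_K=1$. When the steps in a square have ended, the choice $Y'=\{\operatorname{Re}\langle U_j,b\rangle_K>2\kappa\}$ would lower the error by at least $4\kappa^2|Y'|_J$. Hence $|Y'|_J\le\ep_0\kappa^{-2}$. This proves (ii) without delay. The delayed case follows by summing over the stopping squares.

For (iii), let $v'_Q$ be the decrease achieved in $Q$. At scale $N+1$, let it be $\fint_Q|U_N|^2+\ep_0$ on the squares that meet the support. For $\sigma\le\sigma'\le N$, put $\Delta=S_{\sigma'}-S_\sigma$. Then
$$|\Delta|^2=|U_\sigma|^2-|U_{\sigma'}|^2-2\operatorname{Re}U_{\sigma'}\overline\Delta.$$
On a stopping square of $\sigma'$, the function $\Delta$ does not depend on $\eta$ within a part. It is supported on the set $Y'$ of vertices updated between the two times. Since no further step was possible,
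$$\Big|\fint U_{\sigma'}\overline\Delta\Big|\le(\kappa^2|Y'|_J+\ep_0)^{1/2}\Big(\fint|\Delta|^2\Big)^{1/2}.$$
Absorb the last factor and average over the stopping squares. Each resulting term is bounded by the decrease between $\sigma$ and $\sigma'$. The final transition is immediate.
\end{proof}

\subsection{Decomposition of the edge kernel}

\begin{lemma}\label{kernel}
Fix $b\ge1$ and a dyadic grid. Let $M_0$ be large, $L=\log M_0$, and $1/M_0\le\delta,\ep\le1$. Let $0\le A_j\le M_0$ vanish for all but finitely many $j$, with $\sum_j\|A_j-A_{j-1}\|_{L^1}\lesssim1$. Suppose that, on $j$-squares, $A_j$ has row and column sums $O(1)$ and is supported on sets of vertices of normalized measure $O(M_0)$.

Then there are kernels $\bar A_j$, equal to $\sum_c\varrho_c^Q\otimes\one_{Y_c^Q}$ on each dyadic $j$-square $Q=I\times J$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
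\item For fixed $Q$, the sets $Y_c^Q$ are disjoint. The function $\varrho_c^Q$ lies between $0$ and the mean of $A_j(\cdot,\eta)$ over $\eta\in Y_c^Q$.
\item Each $c$ has a top square $Q_c$ and a weight $\pi_c$. Both $\varrho_c^Q$ and $Y_c^Q$ vanish unless $Q\subset Q_c$, and both decrease as $Q$ shrinks. Moreover,
$$|Y_c^Q|_J\le2\pi_c,\qquad\sum_c\pi_c|Q_c|\lesssim L^C\delta^{-4}\ep^{-1}.$$
\item On $Q$, the operator norm of $A_j-\bar A_j$ is at most $\delta$. For all sets $X'$ and $Y'$,
\begin{equation}\label{cut}
\fint_Q(\bar A_j-A_j)\one_{X'\times Y'}\le\ep|Y'|_J+M_0^{-b}.
\end{equation}
\item $\sum_j\|\bar A_j-\bar A_{j-1}\|_{L^1}\lesssim L^C\delta^{-4}$. Also $\bar A_j\le\bar A_{j-1}$, except on squares of total area $O(M_0^C)$. The exponents $C$ do not depend on $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f=M_0^{-10}$. A \emph{cell} is a triple $(Y_c,\varrho_c,\pi_c)$. We start without cells, and children inherit the cells of their parent. In each square we repeat the following operations until neither (b) nor (c) applies.
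\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Remove each cell on which $\fint_IA_j\,d\xi$ has mean less than $f$. Replace $\varrho_c$ by its minimum with the mean of $A_j$ over $Y_c$. If $|Y_c|_J/\pi_c\notin[\frac12,2]$, replace the cell by a new one with the same $Y_c$ and $\varrho_c$, and with $\pi_c=|Y_c|_J$.
\item If \eqref{cut} fails for $X',Y'$, split off each set $Y'\cap Y_c$ as a new cell with the same $\varrho_c$. Return to (a).
\item If the operator norm bound fails, choose $Y'$ as below. Make new cells from the sets $Y'\cap Y_c$ and from the rest of $Y'$, with $\varrho$ equal to the mean of $A_j$. Return to (a).
\end{enumerate}
The weight of a new cell is its normalized measure. After (a), the cells have total normalized measure $O(M_0^{11})$, and $\bar A_j$ has row and column sums $O(1)$.

To choose $Y'$ in (c), decompose a pair of norming vectors into level sets. Only values between $M_0^{-C}$ and $M_0^C$ matter. This gives sets $X',Y'$ with
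$$\Big|\fint_Q(A_j-\bar A_j)\one_{X'\times Y'}\Big|\gtrsim\frac\delta L\,(|X'|_I|Y'|_J)^{1/2}.$$
The bounds for the row sums, the column sums and the entries show that the left side is $\gtrsim(\delta/L)^2|Y'|_J$, and that $|Y'|_J\gtrsim M_0^{-C}$.

We count the operations (c) by means of the potential
$$\iint\big[\bar A-(A+f)\log(1+\bar A/f)\big],$$
which is zero at the start and at the end. On a cell, the best value of $\varrho$ is the mean $\varrho^*$ of $A$, and any other value loses $\gtrsim(\varrho-\varrho^*)^2/(\varrho+\varrho^*+f)$. By the Cauchy--Schwarz inequality, (c) lowers the potential by $\gtrsim(\delta/L)^4|Y'|_J|Q|$.

Lowering $\varrho_c$ in (a) does not raise the potential. The changes of $A$ raise it by $O(L)$ in total. Removing a cell raises it by $O(Lf|Y_c|_J|Q|)$. This last cost can be absorbed, since vertices enter the union of the cells only through (c). Therefore
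$$\sum_{\rm(c)}|Y'|_J|Q|\lesssim L^5\delta^{-4}.$$
Only (c) increases $\bar A$, so (iv) follows.

An operation (b), followed by (a), lowers $\iint\bar A$ by at least $(\ep|Y'|_J+M_0^{-b})|Q|$. Hence the process terminates, and
$$\sum_{\rm(b)}|Y'|_J|Q|\lesssim L^5\delta^{-4}\ep^{-1}.$$

Finally we count the replacements in (a). We use the nonnegative potential
$$\sum_Q|Q|\sum_c\big(|Y_c|_J\log(M_0^{12}/\pi_c)+\pi_c\big),$$
where $Q$ runs over the current squares. Passing to children does not change it. A replacement lowers it by $\gtrsim\pi_c|Q|$, where $\pi_c$ is the new weight. In (b) and (c) we have $|Y'|_J\gtrsim M_0^{-b-C}$, so by concavity of the logarithm they raise it by $O(L|Y'|_J|Q|)$. This proves (ii).
\end{proof}

\subsection{Two estimates for the structured terms}

\begin{lemma}\label{sq}
Let $g_R(\xi,z)$ be indexed by dyadic squares $R=I\times K$, with all but finitely many equal to zero. Write $R^+$ for the parent of $R$. Suppose that
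$$\sup_{\|b\|_K=1}\fint_I|\langle g_R,b\rangle_K|\,d\xi\le\beta,\qquad\sum_R|R|\fint_I\|g_R-g_{R^+}\|_K\,d\xi\le V.$$
If the functions $h_I$ have mean zero and Lipschitz constant $1/|I|$ on $I$, then
$$\sum_R|R|\,\Big\|\fint_Ih_Ig_R\,d\xi\Big\|_K^2\lesssim\beta V.$$
\end{lemma}

\begin{proof}
Write $h_I=\sum_{k\ge1}h_{I,k}$ as a sum of martingale differences. Here $h_{I,k}$ is constant on the $k$-th descendants of $I$, and is $O(2^{-k})$. Put $\mathsf e_R=\|\fint_Ig_R\|_K^2$. Averaging over the $k$-th descendants $R'=I'\times K'$ of $R$, orthogonality gives
$$4^k\Big\|\fint_Ih_{I,k}g_R\Big\|_K^2\lesssim\operatorname{avg}_{R'}\Big\|\fint_{I'}g_R\Big\|_{K'}^2-\mathsf e_R.$$
The norms on the right are $O(2^{3k/2}\beta)$. So we may replace their squares by $\mathsf e_{R'}$, with an error $O(2^{3k/2}\beta\fint_{I'}\|g_R-g_{R'}\|_{K'})$. Multiply by $|R|$ and sum. The terms $\mathsf e_R$ cancel, and the errors add up to $O(k2^{3k/2}\beta V)$. Divide by $4^k$, take square roots, and sum in $k$.
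\end{proof}

\begin{observation}\label{zig}
Fix a bounded integer $k$. To a $j$-square $R=I\times K$ associate the $j$-square $Q(R)=I\times J$ for which $c_I+c_J+c_K\in[k\ell_j,(k+1)\ell_j)$. If functions $\varrho^Q(\xi)$ satisfy $\sum_Q|Q|\fint_I|\varrho^Q-\varrho^{Q^+}|\le V$, then
$$\sum_R|R|\fint_I|\varrho^{Q(R)}-\varrho^{Q(R^+)}|\lesssim V.$$
Indeed, $Q(R^+)$ and $Q(R)^+$ have the same first side, and their second sides are a bounded number of steps apart. So it suffices to compare $I\times J$ with $I\times J'$ for adjacent $J$ and $J'$. Telescope along their ancestors until these coincide. An ancestor $l$ generations above is used only if $J$ or $J'$ touches its boundary, so its variation is counted with weight $O(2^{-l})$.
\end{observation}

\begin{lemma}\label{quiet}
Let $|f|\le2$ be supported in an interval $W$. Let $\varphi$ be admissible and supported in $[-2,2]$, and let $\tau$ be a small power of two. Call $z_0$ \emph{quiet up to $j'$} if $|\fint_Kf|\le\tau$ for every $j\in[j_0,j']$ and every dyadic $K$ with $|K|=\tau\ell_j$ and $\dist(K,z_0)\le8\ell_j$. Then, for $z_0\in W$ outside a set of measure $O(\exp(-c\tau^{-1/4})|W|)$,
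$$\Big|\sum_{j=j_0}^{j'}\int f(z)\varphi_j(z-z_0)\,dz\Big|\lesssim\tau^{1/4}\quad\text{whenever $z_0$ is quiet up to $j'$.}$$
\end{lemma}

\begin{proof}
Each term is $O(\min(\tau,|W|/\ell_j))$. We may therefore assume that $\ell_{j_0}\le|W|$, and omit the term $j=j'$.

Consider the maximal dyadic intervals $K$ of length at most $\tau\ell_{j_0}$ that have a child on which $|\fint f|>\tau$. If $z_0$ is quiet and $j<j'$, then any such $K$ meeting the support of $\varphi_j(\cdot-z_0)$ has $|K|<\tau\ell_j$. So we may delete $f$ on the intervals of length exactly $\tau\ell_{j_0}$. We then write $f=g+\sum_Kf_K$, where $|g|\le\tau\one_{3W}$, and each $f_K$ is bounded, is supported in $K$, and has mean zero.

The maximal truncations of $\sum_j\varphi_j$ have norm $O(q)$ on $L^q$ for $q\ge2$. The functions $f_K$ contribute at most a constant times
$$\sum_K\frac{|K|^2}{(\dist(z_0,K)+|K|/\tau)^2}\le\tau^{1/2}\sum_K\Big(\frac{|K|}{|K|+\dist(z_0,K)}\Big)^{3/2}.$$
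By duality and the maximal theorem, the last sum has $L^q$ norm $O(q|W|^{1/q})$. Chebyshev's inequality with $q\approx\tau^{-1/4}$ finishes the proof.
\end{proof}

\section{From resonances to short lists}\label{s7}

\begin{lemma}\label{select}
Let $|f|\le1$. Consider finitely many pairs $(K,\phi)$, where $K$ is dyadic, $|\phi|\le1$ and $|\fint_Kf\phi|\ge\tau$. Say that $(K,\phi)$ is \emph{linked} to $(K^*,\phi^*)$ if
$$K\subset K^*\qquad\text{and}\qquad\Big|\fint_K\phi\,\overline{\phi^*}\Big|>\tau^2/100.$$
In particular, each pair is linked to itself. Go through the pairs in order of decreasing length, and select a pair unless it is linked to one already selected. Then the selected intervals have total length $O(\tau^{-2}|\bigcup K|)$.
\end{lemma}

\begin{proof}
Let $n=\lceil6\tau^{-2}\rceil$. Consider the selected intervals that lie in fewer than $n$ earlier selected ones, and let $\sigma$ be their total length. Let $g$ be the sum of the corresponding functions $\phi\one_K$, with suitable unimodular coefficients. Then $\int fg\ge\tau\sigma$ and $\|g\|_2^2\le2\sigma$. Hence $\sigma\le2\tau^{-2}|\bigcup K|$. The other selected intervals lie in a set of measure at most $\sigma/n\le\frac13|\bigcup K|$, and we iterate.
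\end{proof}

In the next lemma, the number of functions $b_u$ enters only through a logarithm. This is what makes compression possible.

\begin{lemma}\label{refs}
Let $\tau$ be small, let $m_1,M_1\ge3$, and let $b_u$ be finitely many functions bounded by $1$. Suppose that each point $(x,y)$ of a set $E$ carries the following data, chosen from finite sets:
\begin{itemize}
\item a scale $\rho$ with $\ell_\rho\le1/\tau$, and the dyadic $\rho$-square $I\times J$ containing the point;
\item polynomials $p,q$, an index $u$, and a dyadic interval $K$ such that
$$|K|=\tau\ell_\rho,\qquad\dist(K,z_0)\le\ell_\rho/\tau,\qquad\Big|\fint_KG(x,\cdot)\,b_u\,e(p)\Big|\ge\tau.$$
\end{itemize}
Let $\mathcal G_{u,q}$ be the union of the segments $I\times\{y\}$ over the points with given $u$ and $q$. Assume that $\sum_{u,q}|\mathcal G_{u,q}|\le m_1$. Assume also that the squares $I\times J$ with index $u$ lie in a square $\Omega_u$, and that $\sum_u|\Omega_u|\le M_1$.

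Then there is a system of size
$$\big((m_1\log M_1/\tau)^C,\ \tau^{-C},\ \tau^{-C}\big)$$
that captures $p+q$ at the scale $\rho$, outside a set of measure $O(\tau)$.
\end{lemma}

\begin{proof}
\textsf{Sampling.}
Put $\mathcal G_u=\bigcup_q\mathcal G_{u,q}$. Let $\pi_u(x,K)$ be the supremum of the density of $\mathcal G_u$ in the squares containing the segment $\{x\}\times(-x-K)$. It increases as $K$ shrinks. Choose independent variables $\ep_u$, uniform in $(0,1)$, and put $\Xi=\tau^{-C_1}$ with $C_1$ large.

The \emph{events} of a column $x$ are the triples $(K,u,p)$ carried by its points. Call an event \emph{sampled} if $\ep_u<\Xi\pi_u(x,K)$. Apply Lemma \ref{select} to the sampled events, with $f=G(x,\cdot)$ and $\phi=b_ue(p)$. Each selected event $(K^*,u^*,p^*)$ gives the column the label $(\tau^{-3}K^*,p^*)$. These windows have total length $O(\tau^{-C})$. Call a point \emph{covered} if its event is linked to a selected one.

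\medskip\noindent\textsf{Most points are covered.}
Fix $x$ and $u$. Run the selection without the events of index $u$, and let $\mathcal U_u$ consist of those events of index $u$ that are linked to no selected event and satisfy $\Xi\pi_u<1$. The family $\mathcal U_u$ does not depend on $\ep_u$.

The event of an uncovered point is not sampled. By monotonicity, no event of the same index with a containing interval is sampled either. That event therefore belongs to $\mathcal U_u$.

Consider the points whose events lie in $\mathcal U_u$ and have $\pi_u\approx\alpha$. The set $\mathcal G_u$ has density $O(\tau^{-C}\alpha)$ in their squares $I\times J$ and in all ancestors of these squares. Partition $\bigcup J$ into the maximal dyadic intervals that contain none of the intervals $J$. The parent of such an interval $J'$ is the second side of one of those ancestors. Each of our points with $y\in J'$ has a segment $I\times\{y\}\subset\mathcal G_u$ crossing that ancestor completely. So our points have density $O(\tau^{-C}\alpha)$ in $J'$. Their measure in the column is thus $O(\tau^{-C}\alpha|\bigcup K|)$.

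Summing over dyadic $\alpha$, the uncovered points of index $u$ have measure at most
$$C\tau^{-C}\int\max\{\pi_u(x,K):(K,u,p)\in\mathcal U_u,\ z\in K\}\,dz.$$
Given the other variables, $\Xi$ times this maximum is the probability that some event in $\mathcal U_u$ containing $z$ is sampled. In that case some event of index $u$ containing $z$ is selected. Indeed, on the intervals containing $z$ the two selections agree until this happens.

Sum over $u$ and use Lemma \ref{select}. The expected measure of the uncovered points is $O(\tau^{-C}/\Xi)$, which is $O(\tau)$ for large $C_1$.

\medskip\noindent\textsf{The row labels.}
Suppose that a point is covered by $(K^*,u^*,p^*)$. Since that event was sampled, the square $I\times J$ of the point lies in
$$O_{u^*}=\{\mathcal M\one_{\mathcal G_{u^*}}>\tau^C\ep_{u^*}/\Xi\}\cap\tau^{-3}\Omega_{u^*},$$
where $\mathcal M$ is the planar maximal operator. The weak type $(1,1)$ estimate and concavity give
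$$\mathbb E\sum_u|O_u|\lesssim\tau^{-C}\sum_u|\mathcal G_u|\log\frac{2|\Omega_u|}{|\mathcal G_u|}\lesssim\tau^{-C}m_1\log M_1.$$
Fix the $\ep_u$ so that this bound and the bound for the uncovered points both hold. With $T=(m_1\log M_1/\tau)^C$, we have
$$\Big(\sum_{u,q}\one_{\mathcal G_{u,q}}\Big)\Big(\sum_u\one_{O_u}\Big)\le T$$
outside a set of measure $\tau$. Discard that set.

For each row $y$ and each triple $(u,q,u^*)$, let $\mathcal V$ be the union of the intervals $I$ of the remaining points with these data. Then $\mathcal V\times\{y\}\subset\mathcal G_{u,q}\cap O_{u^*}$. By Observation \ref{mult}, applied to the components of these unions, $\sum|\mathcal V|\lesssim T/\tau$ in each row.

For each row and each triple, apply Lemma \ref{select} with $f=b_u\overline{b_{u^*}}$, with the pairs $(K,e(p-p^*))$, and with threshold $\tau^2/100$. Each selected pair $(K^{**},e(\zeta))$ gives the row the label $(\tau^{-3}K^{**},q+\zeta)$. These windows have total length $O(\tau^{-C}T)$.

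Every remaining point satisfies $|\fint_Ke(p-p^*-\zeta)|\gtrsim\tau^4$ for some selected pair with $K\subset K^{**}$. By \eqref{vdc}, we get $|p-p^*-\zeta|_\rho\lesssim\tau^{-C}$. Thus the labels $p^*$ and $q+\zeta$ capture $p+q$ at the scale $\rho$.
\end{proof}

\section{Proof of the compression theorem}\label{s8}

Fix a smooth $\Phi$ supported in $[-1,1]$, with integral $1$ and with vanishing first and second moments. Then $\Phi-\Phi_{-1}$ is admissible. For a point carrying polynomials $p$ and $q$, write
$$[\varphi_j]=\int F(y,z)G(x,z)e(p(z)+q(z))\,\varphi_j(x+y+z)\,dz.$$

\subsection{Exact phases: the scales before the first resonance}

\begin{proposition}\label{exact}
Suppose that each point of $E$ carries a scale $s\ge0$ and two labels, whose windows contain $w_s$, from a system with multiplicities at most $m$ and $n$. Let $\theta$ be sufficiently small, with $\log(mn)\le1/\theta$.

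Then there is a system of size $((m/\theta)^C,\theta^{-C},\theta^{-C})$ with the following property, outside a set of measure $\theta$. If $s\le j_1\le j_2\le N$ and the system does not capture $p+q$ at the scale $j_2$, then
$$\Big|\sum_{j=j_1}^{j_2}[\psi_j]\Big|+|[\Phi_{j_2}]|\le\theta.$$
\end{proposition}

\begin{proof}
Build the graphs of Section \ref{s5} with $\ep=1$. There are $O(\theta^{-2})$ classes. It suffices to treat one class with errors $O(\theta^4)$, and then to take the union of the systems. Choose powers of two
$$\theta\gg\theta_1\gg\theta_2\gg\theta_3\gg\theta_4\gg\theta_5,$$
each comparable to a sufficiently large fixed power of the preceding one. Put
$$M_0=mn/\theta_5,\qquad R=1/\theta,\qquad n_0=\theta_4^{-3}.$$
Note that $\log M_0\lesssim1/\theta$.

For each edge, choose a scale $j^-$ so that $\ell_{j^-}$ is comparable to $\theta_1^{-1}$ times the length of the shorter of its two components. All our scales then satisfy $\ell_j\lesssim1/\theta_1$. The integral of $F(\eta,z)G(\xi,z)$ against $\Phi_{j^--1}(x+y+z)$ is $O(\theta_1)$. By (G3) and telescoping, it therefore suffices to estimate the sums
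\begin{equation}\label{init}
\sum_{j=j^-}^{j'}\int F(\eta,z)G(\xi,z)\varphi_j(x+y+z)\,dz,\qquad\varphi\in\{\psi,\ \Phi-\Phi_{-1}\},
\end{equation}
for the scales $j'\le j^*$ that precede capture.

\medskip\noindent\textbf{Step 1: the atoms.}
Apply Lemma \ref{input} with $\ep_0=M_0^{-2}$, to $F$ with $\kappa=\theta_2$ and to $G$ with $\kappa=\theta_4$. Write $F=S_j+U_j$ and $G=S'_j+U'_j$.

An atom $u$ of $F$ is \emph{adjacent} to an edge $(\xi,\eta)$ if $\eta\in Y_u$, $j_u\le j^*$ and $z_0\in10RK_u$. Adjacency for atoms of $G$ is defined in the same way. By (G1) and Lemma \ref{input}(i), the number of adjacent atoms has integral $O(R\theta_4^{-2})$ over the edges.

Discard the edges with more than $n_0$ adjacent atoms. Also discard those for which $(y,z_0)$ or $(x,z_0)$ lies in the $10R$-dilates of more than $n_0/\ep_0$ step squares. We lose measure $O(R^2\theta_4)$. The remaining edges are adjacent only to tame atoms, and the squares of the tame atoms have total area at most $\exp(\theta_4^{-4})$.

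\medskip\noindent\textbf{Step 2: the stopping rule.}
An edge \emph{resonates} with an atom $u$ of $F$ at a scale $j\ge j_u$ if there is a dyadic $K'\subset K_u$ with
$$|K'|=\theta_5\ell_j,\qquad\dist(K',z_0)\le4R\ell_j,\qquad\Big|\fint_{K'}G(\xi,\cdot)\,b_u\Big|>\theta_5.$$
For an atom of $G$ we use $\overline{b_u}$ in place of $b_u$.

We go through the scales in increasing order. At scale $j$ we consider the edges with $j\le j^*$ that have been neither discarded nor stopped, and we proceed as follows.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item Stop every edge that resonates with an adjacent atom of $F$.
\item Fix $\eta$ and a dyadic $j$-interval $I$. Suppose that some tame atom of $G$, whose square has first side containing $I$, resonates with a set of remaining edges at $\eta$ of mass $\fint_IA_j^0\,d\xi\ge\theta_5$. Stop these edges, and repeat as long as possible.
\end{enumerate}
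The edges left after this are \emph{alive} at scale $j$. Let $A^1_j$ be the restriction of $A_j^0$ to them.

We claim that, for every $\eta$ and all dyadic $j$-intervals $I,K$ with $\dist(K,-y-I)\le3R\ell_j$,
\begin{equation}\label{unif}
\sup_{\|b\|_K=1}\fint_IA_j^1(\xi,\eta)\,|\langle G(\xi,\cdot),b\rangle_K|\,d\xi\le\theta_3.
\end{equation}
If not, the Cauchy--Schwarz inequality gives
$$\fint_I\fint_IA^1_j(\xi,\eta)A^1_j(\xi',\eta)\,|\langle G(\xi,\cdot),G(\xi',\cdot)\rangle_K|\,d\xi\,d\xi'>\theta_3^2.$$
By Lemma \ref{input}(ii), replacing $G(\xi',\cdot)$ by $S'_j(\xi',\cdot)$ costs $O(\theta_4)$. For an alive edge, $S_j'(\xi',\cdot)$ is on $K$ a sum of at most $n_0$ tame atoms. One such atom therefore satisfies
$$\fint_IA^1_j(\xi,\eta)\,|\langle G(\xi,\cdot),b_u\rangle_K|\,d\xi\gtrsim\theta_3^2/n_0.$$
This is much larger than $\theta_5$, which contradicts (S2).

\medskip\noindent\textbf{Step 3: the stopped edges are captured.}
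Let $\rho$ be the scale at which an edge stops, and put $\tau=\theta_5^2/16$. The function $G(\xi,\cdot)$ is $G(x,\cdot)e(p)$ cut off to a single interval. So the resonant interval $K'$ contains a dyadic $K$ of length $\tau\ell_\rho$ on which the uncut function has correlation at least $\theta_5/2$ with the atom.

We apply Lemma \ref{refs} to the tame atoms, divided by $2$. Since $a\ge1/m$, rule (S1) contributes $O(mR\theta_2^{-2})$ to $\sum|\mathcal G_{u,q}|$. Rule (S2) contributes $O(m/\theta_5)$, because each of its applications removes edges of mass at least $\theta_5$. Moreover $|\Omega_u|\lesssim R^2|R_u|$, so that $\log M_1\lesssim\theta_4^{-4}$.

We obtain a system of the required size that captures the stopped edges from the scale $\rho$ on, outside a set of measure $O(\tau)$. It remains to bound \eqref{init} for edges that are alive at $j'$.

\medskip\noindent\textbf{Step 4: the structured part of $F$.}
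In the $j$-th term of \eqref{init}, write $F=S_j+U_j$. The part $S_j$ involves at most $n_0$ adjacent atoms $u$, each with $z_0\in5K_u$. By (S1), the point $z_0$ is quiet from $j_u$ up to $j'$ for the function $G(\xi,\cdot)b_u$.

Apply Lemma \ref{quiet} with $\tau=\theta_5$ and $W=\xi\cap5K_u$. The exceptional edges have total measure $O(n\exp(\theta_4^{-4}-c\theta_5^{-1/4}))$. For all other edges, the contribution of $S_j$ is $O(n_0\theta_5^{1/4})$. Both quantities are negligible.

For the part $U_j$, it suffices by linearization and Chebyshev's inequality to prove
\begin{equation}\label{goal}
\Big|\sum_j\iiint A_jU_jG\,\varphi_j(x+y+z)\Big|\lesssim\theta_1^{1/2},\qquad A_j=HA_j^0\,\one_{j^-\le j\le j'},
\end{equation}
for all measurable $0\le H\le1$ and all measurable choices of an alive scale $j'$. Note that every delayed version of $A_j$ is at most $A^1_j$.

By Observation \ref{grids}, we may replace $\varphi_j$ by local kernels $k_Q$ from one grid. The components met by $A_j$ have length $\gtrsim\theta_1\ell_j$, so the support hypothesis of Lemma \ref{kernel} holds. Apply that lemma in this grid, with $\delta=\theta_1$, $\ep=\theta_2^3$ and $b$ large. We estimate $\bar A_j$ and $A_j-\bar A_j$ separately.

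\medskip\noindent\textbf{Step 5: the structured part of the kernel.}
For fixed $z$, expand $k_Q$ in a Fourier series on $Q$. Only characters with both frequencies nonzero occur. Their coefficients are $O(\ell_j^{-1})$ and decay rapidly. So it is enough to bound
$$\sum_c\pi_c\sum_Q|Q|\,\Big\|\fint_Ih_I\varrho_c^QG\,d\xi\Big\|_K\Big\|\fint_Jh_J\pi_c^{-1}\one_{Y_c^Q}U_j\,d\eta\Big\|_K.$$
Here $h_I,h_J$ are as in Lemma \ref{sq}, and $K$ is the standard $j$-interval attached to $Q$ as in Observation \ref{zig}.

For the first factor, Lemma \ref{kernel}(i) and \eqref{unif} allow us to take $\beta\lesssim\theta_3$ in Lemma \ref{sq}. The monotonicity of $\varrho_c^Q$ and Observation \ref{zig} give $V\lesssim|Q_c|$.

For the second factor, $\beta\lesssim1$ and $V\lesssim|Q_c|+\upsilon_c/\pi_c$. Here $\upsilon_c$ accounts for the changes of $U_j$ on the sets $Y_c^Q$. These sets are disjoint, so $\sum_c\upsilon_c\lesssim\theta_2^{-2}$ by Lemma \ref{input}(i).

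Since $\sum_c\pi_c|Q_c|\lesssim\theta_2^{-4}$, the Cauchy--Schwarz inequality bounds the whole sum by $O(\theta_3^{1/2}\theta_2^{-4})$. This is negligible.

\medskip\noindent\textbf{Step 6: the uniform parts.}
We apply Proposition \ref{tri} to $A_j-\bar A_j$, $U_j$ and $G$, with
$$\delta=\theta_1,\qquad\kappa=\theta_2,\qquad B=1,\qquad V=\theta_1^{-5},\qquad M=M_0^C.$$
This gives \eqref{goal}, once the hypotheses are checked.

As the clock $v$ we take the local variation of $A_j-\bar A_j$, increased by $1/M$ on the exceptional squares of Lemma \ref{kernel}(iv). Then (H1) and (H2) follow from Lemmas \ref{input} and \ref{kernel}. The bounds for the rows in (H3) are trivial, and \eqref{H3} for $U$ follows from Lemma \ref{input}(ii).

It remains to verify \eqref{H3} for $G$. If $\omega\ge e^R$ it is trivial, because $\theta_2e^R\ge1$. So assume $\omega<e^R$. For $A_\sigma$, the bound follows from \eqref{unif}. If the delay is short, then $\bar A_\sigma\le\bar A_j$, and the bound for every $\eta$ follows from \eqref{unif} and Lemma \ref{kernel}(i).

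For a general delay, let $Y_0$ be the set of $\eta\in Y_J$ with
$$\sup_{\|b'\|_K=1}\fint_I\bar A_\sigma(\xi,\eta)\,|\langle G(\xi,\cdot),b'\rangle_K|\,d\xi>\theta_2,$$
where $I\times J$ belongs to our grid. As in Step 2,
$$\theta_2^2|Y_0|_J\lesssim\fint_I\one_{X_0}(\xi')\fint_{I\times J}\bar A_\sigma(\xi,\eta)\,|\langle G(\xi,\cdot),G(\xi',\cdot)\rangle_K|\,\bar A_\sigma(\xi',\eta)\one_{Y_0}(\eta)\,d\xi\,d\eta\,d\xi'.$$
Here $X_0=\{\xi':\|G(\xi',\cdot)\|_K\ge c\theta_2^2\}$, which has normalized measure $O(M_0^C)$.

For fixed $\xi'$, the kernel $\bar A_\sigma(\xi,\eta)$ is integrated against the product of a nonnegative function of $\xi$ and a nonnegative function of $\eta$. Inequality \eqref{cut} passes to delayed versions by summation, and to such products by level sets. It allows us to replace $\bar A_\sigma(\xi,\eta)$ by $A_\sigma(\xi,\eta)$. By \eqref{unif}, we obtain
$$\theta_2^2|Y_0|_J\lesssim(\theta_3+\theta_2^3)|Y_0|_J+M_0^{C-b}.$$
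Hence $|Y_0|_J\lesssim M^{-2C_0}$ if $b$ is large enough. This proves (H3) and the proposition.
\end{proof}

\subsection{The transitional scales: proof of Proposition \ref{comp}}
By Observation \ref{mult}, we may assume that $\Sy$ has multiplicities at most $m'=2m/\theta^2$ and $n'=2n/\theta^2$. Give each point the labels $p,q$ that capture it at $s=s_\Sy$, and put $r=P_{xy}-p-q$. Call the scales in $[s,s+L_1]$ \emph{transitional}, where $L_1=C\log(\Lambda/\theta)\lesssim1/\theta$ is so large that $|r|_{s+L_1}\le\theta^2$.

Let $\delta=(\theta/\Lambda)^{C_2}$ with $C_2$ large. Suppose that $j$ is transitional for a point. Consider the points of its column that carry the same column label and for which $j$ is also transitional. Call the point \emph{crowded} at $j$ if these have density greater than $\delta/n'$ in the dyadic $j$-interval containing $y$. Also call it crowded if the corresponding statement holds for its row, with $\delta/m'$. Let $s_1$ be the first scale $j\ge s$ at which the point is crowded or $|r|_j\le\theta^2$.

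\medskip\noindent\textsf{The scales $j\ge s_1$.}
In each row, the crowded pairs of a label and an interval have total length $O(L_1m'/\delta)$. Attach to each such pair the labels $q+\zeta$, with a window of length $4\ell_j$ containing the relevant $w_j$. Here $\zeta$ runs over a $\theta^2$-net of the polynomials with oscillation $O(\Lambda)$ on that window, modulo constants. Do the same for the columns, keep the old labels, and apply Observation \ref{mult} again.

The new multiplicities are at most $(m\Lambda/\theta)^C$ and $(n\Lambda/\theta)^C$. Outside a set of measure $O(\theta^2)$, each point has labels $p',q'$ with $|P_{xy}-p'-q'|_{s_1}\le\theta^2$. From $s_1$ on, we may replace $P_{xy}$ by $p'+q'$, up to a unimodular factor and a total error $O(\theta^2)$.

Apply Proposition \ref{exact} with $\theta^3$ in place of $\theta$, both to $(p',q',s_1)$ and to $(p,q,s)$. Let $\Sy'$ be the union of the two resulting systems, with the tolerance increased by $\theta^{-3d}$. It has the required size. The sum of $t_j$ over any interval in $[s_1,s_{\Sy'})$ is then $O(\theta^2)$.

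\medskip\noindent\textsf{The scales $s\le j<\min(s_1,s_{\Sy'})$.}
Here $|t_j|=|[\phi_j]|$, where
$$\phi(t)=\psi(t)\,e\big(r(z_0+\ell_jt)-r(z_0)\big)=c\,\Phi(t)+g'(t),\qquad c=\int\phi.$$
The function $g$ is supported in $[-1,1]$, and $\|g\|_{C^k}\lesssim\Lambda^k$.

If $|r|_j>\theta^{-3d}$, then $|c|\lesssim\theta^3$ by \eqref{vdc}. Otherwise the system obtained for $(p,q,s)$ has not yet captured $p+q$, and so $|[\Phi_j]|\le\theta^3$. The terms $c[\Phi_j]$ therefore add up to $O(L_1\theta^3)$.

We treat the terms $[(g')_j]$ separately for each value of $j-s$. Expanding $g$ in a Fourier series, we may assume at a cost $\Lambda^C$ that $g$ is a fixed bump function supported in $[-2,2]$. We have
$$g'=(g'-g'*\Phi)+\sum_{k\ge0}g*(\Phi_{-k}-\Phi_{-k-1})'.$$
The first term is admissible, and the $k$-th term has the form $2^{-k}\varphi^{(k)}_{-k}$, with $\varphi^{(k)}$ uniformly admissible.

For each of these terms we apply Proposition \ref{tri}. The vertices are the labels, with counting measure divided by $m'$ for rows and by $n'$ for columns. The inputs are $Fe(q)$ and $Ge(p)$, cut off to the windows. The kernel $A$ has modulus $m'n'$ on each relevant point at the single scale $j-k$, and vanishes otherwise.

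Since these points are not crowded at $j$, the row and column sums of $A$ are $O(\delta)$. So the hypotheses hold with $\kappa=\delta$, $B=V=1$ and $M=m'n'/\delta$. Summing over $k$ and over $j-s$, we conclude that the terms $[(g')_j]$ have total $L^1$ norm
$$O\big(L_1\Lambda^C(\log M)^C\delta^{1/2}\big)=O(\theta^4),$$
if $C_2$ is large. Outside a set of measure $O(\theta^2)$, they add up to at most $\theta^2$.

All errors and all exceptional measures are $O(\theta^2)$, and hence at most $\theta$ if $\theta_0$ is small. This proves Proposition \ref{comp}, and with it Theorems \ref{local} and \ref{main}. \qed

\end{document}
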